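\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mN}{\mathcal{N}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}

\title{Hartshorne's conjecture up to almost cubic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth complex projective variety of dimension $n$ and codimension less than $n/2$ is a complete intersection if its degree is at most $\varepsilon(n/\log n)^3$, where $\varepsilon>0$ is an absolute constant. In arbitrary codimension, the best previous bound was linear in $n$.

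The proof shows that the destabilizing part of the normal bundle is a subbundle of rank at most $2$, and then realizes this subbundle as the normal bundle inside a larger variety.
\end{abstract}

\tableofcontents

\section*{Introduction}

A smooth irreducible variety $X\subset\PP^N$ of dimension $n$ and codimension $c$ is a \emph{complete intersection} when $c$ forms suffice to generate its homogeneous ideal. Hartshorne \cite{Ha74} conjectured that this is automatic as soon as $n>2c$. The conjecture is open for every $c\ge2$, and a classical problem is to determine up to which degree $d=\deg X$ it can be proved. Here we prove it, over $\CC$ and in all codimensions at once, for
\[
d\le\varepsilon\Big(\frac{n}{\log n}\Big)^3,
\]
where $\varepsilon>0$ is an absolute constant (Theorem \ref{main}).

Hartshorne showed that the conclusion holds for fixed $d$ and large $n$, and Barth and Van de Ven gave a bound on $d$ of order $n^{1/2}$, see \cite{BV74,Ba75}. Bertram, Ein and Lazarsfeld \cite{BEL91} treated the range $d\le N/2c$, and Park \cite{Pa24} obtained a bound of order $n^{2/3}$ independent of $c$. The Barth--Ionescu conjecture, which says that $d\le n-1$ is enough except for the Grassmannian of lines in $\PP^4$, was proved very recently in \cite{Deg26}. More is known for $c=2$: after work of Ran \cite{Ra83} and of Ballico and Chiantini \cite{BC83}, Holme and Schneider \cite{HS85} covered the range $d<(N-1)(N+5)$ for $N\ge6$. Further criteria in codimension two, including a numerical estimate of order four, are due to Halic \cite{Hal19}.

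Our argument is a study of the globally generated bundle $M=\mN_X(-1)$, where $\mN_X$ is the normal bundle. When $c_1(M)$ is small, $X$ contains many lines, and the jumping lines of $M$ force it to split. This goes back to an idea of \cite{BV74}, which we combine with the Bogomolov inequality.

In our range of degrees, however, $X$ may be of general type, and two further ingredients are needed. The first is numerical: a saturated subsheaf of rank $1$ or $2$ that carries enough of the degree of a globally generated bundle has to be a \emph{subbundle} (Propositions \ref{gap1} and \ref{gap2}). This rests on the positivity of Segre classes, a tool used in codimension two in \cite{HS85}. The second is geometric: under a vanishing hypothesis, a subbundle of $\mN_X$ is the normal bundle of $X$ in a larger projective variety which is smooth along $X$ (Proposition \ref{extension}). Together they reduce the problem to a subvariety of codimension at most $2$ in a complete intersection. In the case of codimension $2$ this complete intersection is covered by lines, and we finish by splitting a rank $2$ bundle on it.

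We do not compute $\varepsilon$, and the method stops at the exponent $3$, see Remark \ref{limit}.

In \S\ref{basic} we collect the results that we quote and bound the codimension in terms of the degree. Jumping lines are the subject of \S\ref{lines}, subsheaves and extensions are studied in \S\ref{subsheaves}, and \S\ref{proof} contains the proof of the main theorem.

\section{Basic material}\label{basic}

\subsection{Notation and conventions}

The ground field is $\CC$. A \emph{manifold} is a smooth irreducible closed subvariety $X\subset\PP^N$. Its dimension, codimension, degree and hyperplane class are $n$, $c$, $d$ and $H$. We often identify a cohomology class $aH^i$ with the number $a$, and we omit pull-backs from the notation. Projective bundles parametrize rank one quotients. A vector bundle \emph{splits} if it is a direct sum of line bundles.

Slopes are taken with respect to $H$ and normalized so that $\mO_X(1)$ has slope $1$. The \emph{slopes of} a rank $r$ bundle are the slopes $\mu_1\ge\dots\ge\mu_r$ of its Harder--Narasimhan factors, each repeated according to its rank.

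The bundle $M=\mN_X(-1)$ is globally generated. If $\Pic X=\ZZ H$ we put $k=c_1(M)$, so that $K_X=(k-n-1)H$, and we call $k$ the \emph{coindex} of $X$.

\subsection{Manifolds of small codimension}

For the first three statements below see \cite[\S\S3.2--3.4]{Laz04}; for the last two see \cite{Fa81} and \cite{Mo67}, respectively.

\begin{theorem}\label{classical}
Let $X\subset\PP^N$ be a manifold.
\begin{enumerate}[label=\textbf{\roman*)},itemsep=1pt]
\item \emph{(Barth--Larsen)} The map $H^i(\PP^N,\ZZ)\to H^i(X,\ZZ)$ is bijective for $i\le n-c$. If $n\ge c+2$, then $X$ is simply connected and $\Pic X=\ZZ H$.
\item \emph{(Fulton--Hansen)} If $\nu\colon W\to\PP^N$ is a finite morphism from an irreducible projective variety with $\dim W>c$, then $\nu^{-1}(X)$ is connected.
\item \emph{(Zak)} If $X$ is nondegenerate, the locus where a given hyperplane is tangent to $X$ has dimension at most $c-1$.
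\item \emph{(Faltings)} If $n\ge c+2$ and $\mN_X$ splits, then $X$ is a complete intersection.
\item \emph{(Noether--Lefschetz, Moishezon)} If $n\ge c+3$ and a very general surface section $S$ of $X$ has $p_g(S)>0$, then $\Pic S=\ZZ H$.
\end{enumerate}
\end{theorem}

If $n\ge3c$, the Chern classes of $M$ are non-negative integers by \textbf{i)}, and the self-intersection formula $c_c(\mN_X)=d$ reads
\begin{equation}\label{degree}
d=1+k+c_2(M)+\dots+c_c(M).
\end{equation}

\begin{lemma}\label{section}
If a general linear section of $X$ of some positive dimension is a complete intersection, then so is $X$.
\end{lemma}
\begin{proof}
It is enough to treat a hyperplane section $X'$. Since $H^1(\mI_{X'}(t))=0$ for all $t$, the maps $H^1(\mI_X(t-1))\to H^1(\mI_X(t))$ are onto, so all these groups vanish. The $c$ equations of $X'$ therefore lift to $X$. The lifts define a complete intersection of dimension $n$ and degree $d$ containing $X$, hence equal to $X$.
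\end{proof}

The next argument is in the spirit of Landsberg's rank restrictions for the second fundamental form \cite{Lan96}.

\begin{lemma}\label{codim}
Let $X$ be nondegenerate. If $1\le e\le c$ and $n\ge c+3e-3$, then $d\ge2^e$. In particular, $n>2c$ implies $c\le3\log_2d$.
\end{lemma}
\begin{proof}
Let $P$ be the variety of pairs $(x,\xi)$, where $\xi$ is a hyperplane tangent to $X$ at $x$. It is a $\PP^{c-1}$-bundle over $X$. Put $\varphi(x,\xi)=\xi$. The kernel of $d\varphi$ at $(x,\xi)$ is isomorphic to the kernel of the Hessian $q_\xi$ of $\xi|_X$, a quadratic form on $T_xX$.

Consider the locus where $\dim\ker q_\xi\ge c+e-1$. On a component of codimension at most $e-1$, the map $\varphi$ would have fibres of dimension at least $c$ by generic smoothness, against Zak's theorem. So the locus has codimension at least $e$. At a general point $x$ we can thus choose independent conormal vectors $\xi_1,\dots,\xi_e$ such that $\dim\ker q_\xi\le c+e-2$ for every non-zero $\xi$ in their span. The union of these kernels has dimension at most $c+2e-3\le n-e$, and outside it the map $(q_{\xi_1},\dots,q_{\xi_e})\colon T_xX\to\CC^e$ is a submersion. Its zero locus therefore has codimension $e$, and meets a general $e$-dimensional subspace $T\subset T_xX$ only at $0$.

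Take local equations $f_1,\dots,f_c$ of $X$ with $df_i(x)=\xi_i$ for $i\le e$. Let $\Pi$ be the $c$-plane through $x$ spanned by $T$ and a complement of $T_xX$ in $\bigcap_{i\le e}\ker\xi_i$. On $\Pi$, the functions $f_{e+1},\dots,f_c$ cut out a smooth germ with tangent space $T$. On this germ the initial forms of $f_1,\dots,f_e$ are the quadrics $-q_{\xi_i}|_T$, which form a regular sequence. So $x$ is an isolated point of multiplicity $2^e$ of $X\cap\Pi$, and $d\ge2^e$. For the last assertion take $e=\lceil c/3\rceil$.
\end{proof}

\subsection{Vector bundles}

The Segre classes of a bundle $E$ are defined by $\sum s_m(E)=c(E^\vee)^{-1}$. If $E$ is globally generated, then
\begin{equation}\label{positive}
c_m(E),\qquad s_m(E),\qquad c_1(E)^m-s_m(E)
\end{equation}
are pull-backs of non-negative combinations of Schubert classes. By Kleiman's transversality theorem they are represented by effective cycles, so they meet products of nef divisors non-negatively. In particular $c_1(E)^2-c_2(E)=s_2(E)$ has this property.

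The following observation is used in \cite{HS85}.

\begin{lemma}\label{angle}
Let $u,v$ be real numbers with $u^2<4v$. If the coefficients of $(1-ut+vt^2)^{-1}$ are non-negative up to order $n\ge2$, then $\sqrt{4v-u^2}\le u\tan\frac{\pi}{n+1}$.
\end{lemma}
\begin{proof}
Write $u=2\rho\cos\theta$ and $v=\rho^2$, with $\rho>0$ and $0<\theta<\pi$. The coefficient of $t^m$ is $\rho^m\sin((m+1)\theta)/\sin\theta$, whence $(n+1)\theta\le\pi$.
\end{proof}

We need two vanishing theorems, see \cite[\S7.3]{Laz04}.

\begin{theorem}\label{vanishing}
Let $E$ be a rank $r$ bundle on a smooth projective variety $X$.
\begin{enumerate}[label=\textbf{\roman*)},itemsep=1pt]
\item \emph{(Le Potier)} If $E$ is ample, then $H^i(E^\vee)=0$ for $i\le\dim X-r$.
\item \emph{(Griffiths)} If $E$ is globally generated and $A$ is an ample line bundle, then $H^i(K_X\otimes E\otimes\det E\otimes A)=0$ for $i>0$.
\end{enumerate}
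\end{theorem}

\begin{lemma}\label{bogomolov}
Let $X$ be a manifold with $n\ge c+4$ and let $E$ be a bundle on $X$ with slopes $\mu_i$. Then $2\ch_2(E)\le\sum\mu_i^2$. Suppose that equality holds, that the $\mu_i$ are integers, and that either $E$ is semistable or $X$ is Fano. Then $E\simeq\bigoplus\mO_X(\mu_i)$.
\end{lemma}
\begin{proof}
If $G$ is a Harder--Narasimhan factor of rank $r$ and slope $\mu$, the Bogomolov inequality \cite[Theorem 7.3.1]{HL10} gives
\[
2\ch_2(G)\le2\ch_2(G^{\vee\vee})\le r\mu^2.
\]
Summing over the factors proves the first assertion.

In case of equality, each $G$ agrees with $G^{\vee\vee}$ outside codimension $3$, and $G^{\vee\vee}(-\mu)$ is reflexive and semistable with $c_1=\ch_2=0$. By \cite[Theorem 2]{Si92} such a sheaf is a successive extension of stable bundles with vanishing Chern classes, and these are flat by the Donaldson--Uhlenbeck--Yau theorem. Since $X$ is simply connected, $G^{\vee\vee}\simeq\mO_X(\mu)^r$. This settles the semistable case. In general, $E$ is filtered by line bundles on an open set $U$ whose complement has codimension at least $3$. If $X$ is Fano, then $H^1(U,\mO(t))=H^1(X,\mO(t))=0$ for all $t$ by Kodaira vanishing. So $E|_U$ splits, and hence $E$ does.
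\end{proof}

\section{Jumping lines}\label{lines}

Let $X$ be a manifold with $n\ge c+4$ and $2k\le n$. By Mori's theorem, every point of $X$ lies on a rational curve of anticanonical degree at most $n+1$. This curve is a line, because $2(n+1-k)>n+1$. If $x\in X$ is general, all lines of $X$ through $x$ are free, and they form a smooth projective scheme $\mathcal L_x$ of pure dimension $n-1-k$, see \cite[\S\S II.3, II.5]{Ko96}.

The use of the most special lines through a point in the next proof comes from \cite{BV74}.

\begin{proposition}\label{split}
Let $X$ and $x$ be as above and let $E$ be a bundle of rank $r$ on $X$. Assume that the splitting type $(b_1,\dots,b_r)$ of $E$ on every line through $x$ satisfies
\[
\sum_{i<j}|b_i-b_j|<n-1-k.
\]
Then $E$ splits.
\end{proposition}
\begin{proof}
Among the types occurring on $\mathcal L_x$, choose $b_1\ge\dots\ge b_r$ maximal for the dominance order. The set $Z\subset\mathcal L_x$ of lines of this type is closed, by semicontinuity. Near a point $\ell\in Z$, the family of restrictions of $E$ is induced from the versal deformation of $E|_\ell$, whose base is smooth of dimension $h^1(\mathcal End\,E|_\ell)$. Thus
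\[
\operatorname{codim}Z\le h^1(\mathcal End\,E|_\ell)=\sum_{b_i>b_j}(b_i-b_j-1).
\]

On the family of lines parametrized by the reduced scheme $Z$, the pull-back of $E$ has a relative Harder--Narasimhan filtration by subbundles. Its factors are $V_\beta\otimes\mO(\beta H)$, where $\beta$ runs over the distinct values of the $b_i$ and $V_\beta$ is a bundle on $Z$. Restricting to the section contracted to $x$, we obtain a flag in the trivial bundle $E_x\otimes\mO_Z$ with factors $V_\beta$. This defines a morphism from $Z$ to a flag variety of dimension $\#\{(i,j):b_i>b_j\}$. By hypothesis $\dim Z$ is larger than this number, so some curve is contracted.

On the normalization $\Gamma$ of that curve all the $V_\beta$ are trivial. Therefore, on the ruled surface over $\Gamma$, the bundle $E$ is filtered by the line bundles $\mO(b_iH)$. Since $H^2>0$ on this surface and $H^4(X,\ZZ)=\ZZ H^2$, we get
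\[
2\ch_2(E)=\sum b_i^2.
\]

Now let $F\subset E$ be a subsheaf of rank $q$ with $c_1(F)=t$. It gives a non-zero section of $(\wedge^qE)(-t)$. A line $\ell\in Z$ is free, so it deforms to a line on which this section is non-zero. By semicontinuity $H^0(\ell,(\wedge^qE)(-t))\ne0$, that is $t\le b_1+\dots+b_q$. Hence the sequence $(\mu_i)$ of slopes of $E$ is dominated by $(b_i)$. By strict convexity $\sum\mu_i^2\le\sum b_i^2$, with equality only if $\mu_i=b_i$ for all $i$. Lemma \ref{bogomolov} forces equality and shows that $E$ splits.
\end{proof}

\begin{corollary}\label{fano}
A manifold with $c\ge2$, $n\ge c+4$ and $n\ge ck+2$ is a complete intersection.
\end{corollary}
\begin{proof}
On any line the type of $M$ satisfies $b_i\ge0$ and $\sum b_i=k$. Hence $\sum_{i<j}|b_i-b_j|\le(c-1)k<n-1-k$. So $M$ splits, and Faltings' theorem applies.
\end{proof}

\section{Subsheaves and extensions}\label{subsheaves}

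\subsection{Subsheaves of large degree}

In this subsection $X$ is a manifold with $\Pic X=\ZZ H$, and $E$ is a globally generated bundle of rank $r$ with $c_i(E)=\gamma_iH^i$, $\gamma_i\in\ZZ$. Let $F\subset E$ be a saturated subsheaf of rank $q$ which is \emph{not} a subbundle, and put
\[
b=c_1(F),\qquad a=\gamma_1-b.
\]

The zero scheme $Y$ of $\mO_X(b)\to\wedge^qE$ is non-empty, and its codimension $j$ satisfies $2\le j\le\binom rq$. Let $\widetilde X$ be a resolution of the blow-up of $X$ along $Y$, and write $\mI_Y\mO_{\widetilde X}=\mO_{\widetilde X}(-Z)$. The line subbundle $\mO(bH+Z)\subset\wedge^qE$ is decomposable at the general point, hence everywhere. So on $\widetilde X$ there is an exact sequence of bundles
\[
0\to\widetilde F\to E\to Q\to0,\qquad D:=c_1(Q)=aH-Z.
\]
The bundle $Q$ is globally generated, so $D$ is nef, and $DH^{n-1}=ad$. Using \eqref{positive} and the effectivity of $aH-D$, we obtain
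\begin{equation}\label{bounds}
0\le s_m(Q)\,D^iH^{n-m-i}\le D^{m+i}H^{n-m-i}\le a^{m+i}d.
\end{equation}
Moreover $Z^iH^{n-i}=0$ for $1\le i<j$, so
\begin{equation}\label{segre}
v:=ZD^{j-1}H^{n-j}=(-1)^{j-1}Z^jH^{n-j}\ge1.
\end{equation}
Indeed, this number is the degree of the top-dimensional part of the Segre class of $Y$ in $X$, which is a non-zero effective cycle \cite[\S4.3]{Fu98}.

\begin{proposition}\label{gap1}
If $q=1$ and $b\ge1$, then $b^{n-r}\le a^nd$.
\end{proposition}
\begin{proof}
Write $s_m(E)=h_mH^m$. From $c(E^\vee)=(1-bH-Z)\,c(Q^\vee)$ we get
\begin{equation}\label{sm}
s_m(Q)=(h_m-bh_{m-1})H^m-h_{m-1}H^{m-1}Z.
\end{equation}
Multiplying by $H^{n-m}$ and using \eqref{bounds} gives $0\le h_m-bh_{m-1}\le a^m$ for $1\le m\le n$. In particular $h_m\ge b^m$. Now take $m=n-j+1$ and multiply \eqref{sm} by $D^{j-1}$. By \eqref{bounds} and \eqref{segre},
\[
b^{n-j}\le h_{m-1}v\le(h_m-bh_{m-1})\,H^mD^{j-1}\le a^nd.
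\]
It remains to recall that $j\le r$.
\end{proof}

\begin{proposition}\label{gap2}
Let $q=2$. Suppose that $t>0$ satisfies $at\le\frac12$ and $\gamma_2t^2>\sum_{i\ne2}\gamma_it^i$. Then $2^{n-j}t\le a^{j-1}d$.
\end{proposition}
\begin{proof}
Put $m_0=n-j+1$ and $u=D^{j-1}H^{m_0}$, and define
\[
\sigma_m=(-1)^ms_m(Q)\,(dD^{j-1}-uH^{j-1})\,H^{m_0-m}\qquad(0\le m\le m_0),
\]
with $\sigma_m=0$ for $m<0$. Then $\sigma_0=0$ and $\sigma_1=dv\ge d$. By \eqref{bounds} we also have $|\sigma_m|\le a^{m+j-1}d^2$.

The class $c(\widetilde F)=c(E)\sum(-1)^ms_m(Q)$ has no terms of degree greater than $2$. Hence the numbers $y_m=\sigma_mt^m$ satisfy
\[
\sum_i\gamma_it^i\,y_{m+2-i}=0\qquad(1\le m\le m_0-2).
\]
In this relation the coefficient of $y_m$ exceeds the sum of all the others. Therefore the maximum of the $|y_m|$, which is positive, can only be attained at $m=m_0-1$ or $m=m_0$. It follows that
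\[
dt\le y_1\le a^{j-1}d^2\,2^{-(m_0-1)},
\]
as required.
\end{proof}

\subsection{Extending a manifold along a subbundle}

We now enlarge $X$ in prescribed normal directions. The thickenings are built as in the theory of multiple structures \cite{BF86}, and their limit is algebraized by counting sections as in \cite{Ha68}.

\begin{proposition}\label{extension}
Let $X\subset\PP^N$ be a manifold with $n>c$. Let $G\subset\mN_X$ be a subbundle of rank $r\ge1$ whose slopes are at least $1$, and assume that
\begin{equation}\label{obstruction}
H^1\big(X,(\mN_X/G)\otimes\Sym^jG^\vee\big)=0\quad\text{for all }j\ge2.
\end{equation}
Then $X$ lies on an irreducible variety $W\subset\PP^N$ of dimension $n+r$, smooth along $X$, such that $\mN_{X/W}=G$.
\end{proposition}
\begin{proof}
Put $\mI=\mI_X$ and $K=(\mN_X/G)^\vee\subset\mI/\mI^2$. We first construct ideals $\mI\supset\mI_1\supset\mI_2\supset\cdots$ which locally have the form
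\[
\mI_m=(y_1,\dots,y_{c-r})+\mI^{m+1},
\]
where the $y_i\in\mI$ lift a basis of $K$. Let $\mI_1$ be the preimage of $K$. Given $\mI_m$, its local form yields an exact sequence of bundles on $X$
\[
0\to\Sym^{m+1}G^\vee\to\mI_m/\mI\mI_m\to K\to0,
\]
in which the first term is the image of $\mI^{m+1}$. By \eqref{obstruction} this term has a complement, and we let $\mI_{m+1}\subset\mI_m$ be its preimage. Locally $\mI_{m+1}=(y'_1,\dots,y'_{c-r})+\mI^{m+2}$ with $y_i'-y_i\in\mI^{m+1}$, so the induction goes on.

Let $X_m$ be the scheme defined by $\mI_m$. It is irreducible and has no embedded points. For an affine open set $U\subset\PP^N$ meeting $X$, put $B=\varprojlim\mO(X_m\cap U)$. This ring is noetherian and $\mI$-adically complete, and its associated graded ring is the symmetric algebra of $G^\vee|_{X\cap U}$. So $B$ is a regular domain, of dimension $n+r$ at each point of $X\cap U$. The forms vanishing on all the $X_m$ thus define an irreducible variety $W\supset X$, with $\mO(W\cap U)\subset B$. For $x\in X\cap U$ the map $\widehat\mO_{W,x}\to\widehat B_x$ is onto, whence $\dim W\ge n+r$.

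To obtain the opposite inequality, filter the degree $t$ part of the homogeneous coordinate ring of $W$ by the ideals $\mI,\mI_1,\mI_2,\dots$. The filtration is separated, and its factors embed into the spaces $H^0(X,\Sym^iG^\vee(t))$. The slopes of $\Sym^iG^\vee$ are at most $-i$ by \cite[Theorem 3.1.4]{HL10}, so these spaces vanish for $i>t$. Fixing an injection $G^\vee\to\mO_X(e)^r$ with $e\ge0$, we see that their total dimension is $O(t^{n+r})$. Hence $\dim W=n+r$.

Let $\nu\colon W^\nu\to W$ be the normalization. Since $B$ is normal, it contains the normalization of $\mO(W\cap U)$. Reducing modulo $\mI$ gives a section $s\colon X\to\nu^{-1}(X)$ of $\nu$, which is a closed immersion. The surjection $\widehat\mO_{W^\nu,s(x)}\to\widehat B_x$ is an isomorphism, because its source is a domain of dimension $n+r$. So at $s(x)$ the variety $W^\nu$ is smooth, $\nu$ is unramified, and $\nu^{-1}(X)$ coincides with $s(X)$. Thus $s(X)$ is open and closed in $\nu^{-1}(X)$, and the Fulton--Hansen theorem gives $s(X)=\nu^{-1}(X)$. It follows that $\nu$ is an isomorphism near $X$. Hence $W$ is smooth along $X$, and $\mN_{X/W}=G$ by the choice of $\mI_1$.
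\end{proof}

\begin{remark}\label{cut}
The singular locus of $W$ misses $X$, so it has dimension less than $c$. Cutting $X\subset W$ with a general linear space of codimension $c$, we obtain manifolds $X'\subset V$ with
\[
\dim V=n-c+r,\qquad\operatorname{codim}V=c-r,\qquad\mN_{X'/V}=G|_{X'}.
\]
\end{remark}

\section{Manifolds of almost cubic degree}\label{proof}

\begin{theorem}\label{main}
There is a constant $\varepsilon>0$ such that every manifold with
\[
n>2c\qquad\text{and}\qquad d\le\varepsilon\Big(\frac n{\log n}\Big)^3
\]
is a complete intersection.
\end{theorem}

The proof occupies \S\S\ref{minimal}--\ref{end}.

\subsection{A minimal counterexample}\label{minimal}

Suppose that the theorem is false. For each $\varepsilon$ in a sequence tending to $0$, choose a counterexample $X$ with $c$ as small as possible. Then $X$ is nondegenerate, $c\ge2$, and $n\to\infty$. The symbols $O$ and $o$ refer to this sequence, and all assertions are meant for its sufficiently late terms.

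Put $L=\log n$. We have $d=o(n^3/L^3)$, and $c=O(L)$ by Lemma \ref{codim}. In particular $n\ge3c$, so the $\gamma_i=c_i(M)$ are non-negative integers with sum $d$, by \eqref{degree}. Corollary \ref{fano} gives $ck\ge n-1$. Consequently
\begin{equation}\label{sizes}
n/L=O(k),\qquad d=o(k^3),\qquad \log k\le\log d=O(L).
\end{equation}
Finally, since $(n-c)/n\to1$, the minimality of $c$ has the following consequence:
\begin{itemize}
\item[$(*)$] every manifold of dimension between $n-c$ and $n$, codimension less than $c$ and degree at most $d/2$ is a complete intersection.
\end{itemize}

\subsection{The slopes of the normal bundle}

\begin{claim}\label{noline}
The bundle $M$ has no line subbundle $\mO_X(b)$ with $b\ge k/3$.
\end{claim}
\begin{proof}
Suppose it has one, with quotient $Q$. The bundle $Q^\vee(k-b)\simeq\wedge^{c-2}Q$ is globally generated. Since $2b+1>k-b$, the bundle $Q^\vee(j(b+1)-1)$ is ample for all $j\ge2$. By Le Potier's theorem, \eqref{obstruction} holds for $G=\mO_X(b+1)$.

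Take $X'\subset V$ as in Remark \ref{cut}. As $\Pic V=\ZZ H$, the divisor $X'$ belongs to $|\mO_V(b+1)|$, so $\deg V\le d/2$. By $(*)$ the manifold $V$ is a complete intersection. Then so is $X'$, and Lemma \ref{section} gives a contradiction.
\end{proof}

\begin{claim}\label{slopes}
We have $\gamma_2=(\frac14+o(1))k^2$, and the two largest slopes $\mu_1,\mu_2$ of $M$ are both $(\frac12+o(1))k$.
\end{claim}
\begin{proof}
The slopes of $M$ are non-negative with sum $k$. If $\mu_1>k/2$, the maximal destabilizing subsheaf has rank one, so it is $\mO_X(\mu_1)$. It is not a subbundle, by Claim \ref{noline}. Proposition \ref{gap1} then gives
\[
\mu_1\le(k-\mu_1)(dk^c)^{1/n}=(k-\mu_1)(1+o(1)).
\]
So in every case $\mu_1\le(\frac12+o(1))k$. By Lemma \ref{bogomolov},
\begin{equation}\label{bog}
k^2-2\gamma_2\le\sum\mu_i^2\le\mu_1^2+\mu_2(k-\mu_1)\le\mu_1k,
\end{equation}
whence $\gamma_2\ge(\frac14-o(1))k^2$.

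Let $\tau$ be a limit point of the bounded sequence $\gamma_2/k^2$. For $i\ge3$ we have $\gamma_i/k^i\le d/k^3\to0$. Hence, for each fixed $m$, the non-negative numbers $s_m(M)/k^m$ converge along a subsequence to the $m$-th coefficient of $(1-t+\tau t^2)^{-1}$. Lemma \ref{angle} excludes $\tau>\frac14$, so $\gamma_2/k^2\to\frac14$. The assertion on $\mu_1$, and then the one on $\mu_2$, follow from \eqref{bog}.
\end{proof}

Put $f=\mu_1+\mu_2$ and $a=k-f$. Then $a=o(k)$, so the Harder--Narasimhan filtration of $M$ has a term $F$ of rank $2$, with $c_1(F)=f$. If $c=2$, then $F=M$ and $a=0$. Note also that
\begin{equation}\label{ksquare}
k^2=O(\gamma_2)=O(d).
\end{equation}

\begin{claim}
The sheaf $F$ is a subbundle of $M$.
\end{claim}
\begin{proof}
Suppose not, and set $t=10/k$. Then $at=o(1)$ and $\gamma_2t^2=25+o(1)$, while
\[
\sum_{i\ne2}\gamma_it^i\le1+10+dt^3=11+o(1)
\]
by \eqref{sizes}. Proposition \ref{gap2} yields $2^{n-j}\le k^jd$ for some $j\le c^2$. This means $n=O(L^3)$, which is absurd.
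\end{proof}

\subsection{The rank 2 subbundle}

From now on $Q=M/F$. It is a globally generated bundle with $c_1(Q)=a$ and $0\le c_2(Q)\le a^2$. Therefore
\[
\gamma:=c_2(F)=\gamma_2-fa-c_2(Q)=(\tfrac14+o(1))k^2.
\]
The bundle $F(a)\simeq F^\vee(k)$ is a quotient of $M^\vee(k)\simeq\wedge^{c-1}M$, so it is globally generated. Let $\Delta=f^2-4\gamma$ be the discriminant of $F$, which does not change under twisting.

The congruence in the next proof is a form of Schwarzenberger's conditions, cf. \cite[\S I.6]{OSS80}.

\begin{claim}\label{discriminant}
We have $\Delta\ge0$.
\end{claim}
\begin{proof}
Assume $\Delta<0$. Lemma \ref{angle}, applied to the Segre classes of $F(a)$, gives $|\Delta|=O(k^2/n^2)$. By \eqref{ksquare} this is $o(n)$. Choose a prime $p\equiv3\pmod4$ dividing $4|\Delta|-1$. Then $4\Delta\equiv-1$, so $\Delta$ is not a square modulo $p$. Since $p=o(n)$, the Barth--Larsen theorem shows that $H^{p+1}\ne0$ in $H^*(X,\ZZ/p)$.

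Let $x_1,x_2$ be the Chern roots of $F$, and let $\lambda_1,\lambda_2\in\mathbb F_{p^2}$ be the roots of $T^2-fT+\gamma$. Modulo $p$ we have $x_1^m+x_2^m=(\lambda_1^m+\lambda_2^m)H^m$ for all $m$. The first Steenrod power sends $x^2$ to $2x^{p+1}$ for every class $x$ of degree two. Applying it to the case $m=2$, we obtain
\[
\lambda_1^{p+1}+\lambda_2^{p+1}=\lambda_1^2+\lambda_2^2.
\]
Frobenius exchanges $\lambda_1$ and $\lambda_2$, so the left-hand side is $2\lambda_1\lambda_2$. Thus $p$ divides $\Delta$, a contradiction.
\end{proof}

If $F$ were semistable, Lemma \ref{bogomolov} would give $\Delta=0$ and $F\simeq\mO_X(f/2)^2$, against Claim \ref{noline}. So there is an exact sequence
\begin{equation}\label{F}
0\to\mO_X(\mu_1)\to F\to\mI_Y(\mu_2)\to0,\qquad g:=\mu_1-\mu_2\ge1.
\end{equation}
Here $Y\subset X$ is a local complete intersection of codimension $2$, non-empty by Claim \ref{noline}. Its class is
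\[
\delta:=c_2(F(-\mu_1))=\tfrac14(g^2-\Delta)\le\tfrac14g^2.
\]
Apply Proposition \ref{gap1} to $\mO_X(\mu_1+a)\subset F(a)$. It gives $\mu_1+a\le(\mu_2+a)(dk^2)^{1/n}$, and therefore
\begin{equation}\label{g}
g=O(kL/n).
\end{equation}
Together with \eqref{ksquare} and \eqref{sizes}, this shows that $\delta=o(n/L)=o(k)$.

Let $S$ be a very general surface section of $X$. Since $K_S=(k-3)H$ is effective, $\Pic S=\ZZ H$ by Theorem \ref{classical}. Let $\xi$ be the tautological class on $P=\PP(F|_S)$.

\begin{claim}\label{nef}
The class $\xi-\frac k3H$ is nef on $P$.
\end{claim}
\begin{proof}
Let $C\in|mH|$ be an irreducible curve on $S$, with normalization $\widetilde C$, and let $w$ be the degree of the pull-back of $Y\cap S$ to $\widetilde C$. By \eqref{F}, the pull-back of $F$ to $\widetilde C$ is an extension of line bundles of degrees $\mu_1md+w$ and $\mu_2md-w$. It suffices to show that both degrees are at least $\frac k3md$.

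Blow up points of $S$ until the ideal of $Y\cap S$ becomes invertible. Write it as $\mO(-\sum a_iE_i)$, where the $E_i$ are the total exceptional divisors and the $a_i$ are non-negative integers. The sum $\sum a_i^2$ is the total Samuel multiplicity of $Y\cap S$. As this scheme is a local complete intersection, the sum equals its length $\delta d$.

If $m_i$ is the multiplicity of the strict transform of $C$ at the $i$-th centre, then $w=\sum a_im_i$, and the genus formula gives
\[
\sum m_i(m_i-1)\le m(m+k-3)d+2\le km^2d.
\]
By the Cauchy--Schwarz inequality,
\[
w\le\sum a_i+\sum_{m_i\ge1}a_i(m_i-1)\le\big(\delta+\sqrt{\delta k}\big)md.
\]
The factor $\delta+\sqrt{\delta k}$ does not depend on $C$ and is $o(k)$, while $\mu_2=(\frac12+o(1))k$.
\end{proof}

\begin{claim}\label{unobstructed}
We have $H^1(X,Q\otimes\Sym^jF^\vee(-t))=0$ for all $j\ge2$ and $t\ge0$.
\end{claim}
\begin{proof}
We may assume $Q\ne0$, and we first work on $S$. A globally generated bundle of rank greater than $2$ on a surface has a nowhere vanishing section. So $Q|_S$ has a filtration whose factors are copies of $\mO_S$ and one globally generated bundle of rank at most $2$ and determinant $\mO_S(a)$.

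For each factor $T$, the bundle $R=T^\vee(a)$ is globally generated, and $T^\vee=R\otimes\det R\otimes\mO_S(-u)$ with $u\le2a$. By Serre duality, $H^1(S,T\otimes\Sym^jF^\vee(-t))$ is dual to
\[
H^1\big(P,K_P\otimes R\otimes\det R\otimes\mO_P(A)\big),\qquad A=(j+2)\xi-(f+u-t)H.
\]
We have $f+u\le k+a<\frac43k$. Hence $A$ is the sum of the nef and relatively ample class $(j+2)(\xi-\frac k3H)$ and a positive multiple of $H$. So $A$ is ample, and the group vanishes by Griffiths' theorem.

This proves the statement on $S$. If it holds on a hyperplane section of a linear section of $X$, then on that linear section the group for $t+1$ surjects onto the group for $t$. These groups vanish for $t\gg0$, so they vanish for all $t\ge0$. We conclude by induction on the dimension.
\end{proof}

\subsection{Reduction to codimension two}\label{end}

By Claim \ref{unobstructed}, Proposition \ref{extension} applies to $G=F(1)$. Let $X'\subset V$ be as in Remark \ref{cut}; when $c=2$, the manifold $V$ is a projective space. Put $s=\deg V$.

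By the Barth--Larsen theorem $[X']=(d/s)H^2$ on $V$. The self-intersection formula gives
\[
d/s=c_2(G)=\gamma+f+1,
\]
so $s=O(d/k^2)$ and $s\le d/2$. By $(*)$, $V$ is a complete intersection. Since $\mN_V(-1)|_{X'}=Q|_{X'}$, the coindex of $V$ is $a$, and $a<s$ by \eqref{degree}. Using \eqref{g} we obtain
\begin{equation}\label{small}
a<s\le sg^2=O(dL^2/n^2)=o(n).
\end{equation}

We have $\det\mN_{X'/V}=\mO_{X'}(f+2)$ and $H^2(V,\mO_V(-f-2))=0$. The Hartshorne--Serre correspondence \cite{Ar07} therefore provides a rank $2$ bundle $E$ on $V$ with a section whose zero scheme is $X'$:
\begin{equation}\label{serre}
0\to\mO_V\to E\to\mI_{X'/V}(f+2)\to0.
\end{equation}
Its restriction to $X'$ is $G|_{X'}$, so its discriminant is $\Delta\ge0$.

\begin{claim}
The bundle $E$ splits.
\end{claim}
\begin{proof}
If $E$ is semistable, this follows from Lemma \ref{bogomolov}. Otherwise there is an integer $\beta$ with $g':=2\beta-f-2>0$ and a section $\sigma$ of $E(-\beta)$ whose zero scheme $Y'$ is empty or of codimension $2$. By \eqref{serre}, $\sigma$ maps to a non-zero section of $\mI_{X'/V}(f+2-\beta)$, so $\beta<f+2$. Hence
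\[
\deg Y'=s\big(c_2(E)-\beta(f+2-\beta)\big)<s\,c_2(E)=\deg X'.
\]
Thus $\sigma$ does not vanish identically on $X'$, and $F(1-\beta)|_{X'}$ has a non-zero section. Restricting \eqref{F} to the general linear section $X'$, we find $\beta-1\le\mu_1$, that is $g'\le g$. Consequently
\[
\deg Y'=\tfrac s4(g'^2-\Delta)\le\tfrac14sg^2.
\]

Let $x\in V\setminus Y'$ be general, let $\ell\subset V$ be any line through $x$, and let $j$ be the length of $\ell\cap Y'$. A general linear space containing $\ell$, of dimension complementary to that of $Y'$, meets $Y'$ in a finite scheme. This scheme has length $\deg Y'$, because $Y'$ is Cohen--Macaulay. So $j\le\deg Y'$. The section $\sigma$ shows that
\[
E|_\ell\simeq\mO_\ell(\beta+j)\oplus\mO_\ell(f+2-\beta-j).
\]
By \eqref{small}, the two degrees differ by at most $g+\frac12sg^2=o(n)$, whereas $V$ has dimension $(1+o(1))n$ and coindex $o(n)$. Proposition \ref{split} applies to $V$ and $E$.
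\end{proof}

Thus $X'$ is cut out on the complete intersection $V$ by two hypersurfaces. By Lemma \ref{section}, $X$ is a complete intersection. This contradiction proves Theorem \ref{main}. \qed

\subsection{Final remarks}

\begin{remark}
Some restriction on the codimension is necessary, since the Segre variety $\PP^1\times\PP^{n-1}$ has degree $n$ and codimension $n-1$. However, after shrinking $\varepsilon$, the condition $n>2c$ in Theorem \ref{main} can be replaced by $n\ge c+3\log_2d$. Indeed, we may assume that $X$ is nondegenerate and $d\ge2$. Lemma \ref{codim} with $e=\lfloor\log_2d\rfloor+1$ shows that $c\le\log_2d$, and the degree bound then implies $n>2c$.
\end{remark}

\begin{remark}\label{limit}
The exponent $3$ enters twice. It gives the estimate $d=o(k^3)$, which leaves $M$ with only two large slopes, and it gives the bound \eqref{small} on the jumping order of $E$. We do not know how to carry out either step in substantially larger degree.
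\end{remark}

\begin{thebibliography}{OSS80}

\bibitem[Ar07]{Ar07} E. Arrondo, \emph{A home-made Hartshorne--Serre correspondence}, Rev. Mat. Complut. 20 (2007).

\bibitem[Ba75]{Ba75} W. Barth, \emph{Submanifolds of low codimension in projective space}, Proceedings of the International Congress of Mathematicians (Vancouver, 1974), 1975.

\bibitem[BC83]{BC83} E. Ballico, L. Chiantini, \emph{On smooth subcanonical varieties of codimension $2$ in $\PP^n$, $n\ge4$}, Ann. Mat. Pura Appl. 135 (1983).

\bibitem[BEL91]{BEL91} A. Bertram, L. Ein, R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991).

\bibitem[BF86]{BF86} C. B\u{a}nic\u{a}, O. Forster, \emph{Multiplicity structures on space curves}, Contemp. Math. 58 (1986).

\bibitem[BV74]{BV74} W. Barth, A. Van de Ven, \emph{A decomposability criterion for algebraic $2$-bundles on projective spaces}, Invent. Math. 25 (1974).

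\bibitem[Deg26]{Deg26} \emph{On projective varieties of degree less than their dimension}, preprint, arXiv:2612.15357 (2026).

\bibitem[Fa81]{Fa81} G. Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. 62 (1981).

\bibitem[Fu98]{Fu98} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[Ha68]{Ha68} R. Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968).

\bibitem[Ha74]{Ha74} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem[Hal19]{Hal19} M. Halic, \emph{Criteria for complete intersections}, arXiv:1907.11121 (2019).

\bibitem[HL10]{HL10} D. Huybrechts, M. Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[HS85]{HS85} A. Holme, M. Schneider, \emph{A computer aided approach to codimension $2$ subvarieties of $\PP_n$, $n\ge6$}, J. Reine Angew. Math. 357 (1985).

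\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[Lan96]{Lan96} J. M. Landsberg, \emph{Differential-geometric characterizations of complete intersections}, J. Differential Geom. 44 (1996).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem[Mo67]{Mo67} B. Moishezon, \emph{Algebraic homology classes on algebraic varieties}, Izv. Akad. Nauk SSSR Ser. Mat. 31 (1967).

\bibitem[OSS80]{OSS80} C. Okonek, M. Schneider, H. Spindler, \emph{Vector Bundles on Complex Projective Spaces}, Birkh\"auser, 1980.

\bibitem[Pa24]{Pa24} J. Park, \emph{Some remarks on smooth projective varieties of small degree and codimension}, arXiv:2405.11933 (2024).

\bibitem[Ra83]{Ra83} Z. Ran, \emph{On projective varieties of codimension $2$}, Invent. Math. 73 (1983).

\bibitem[Si92]{Si92} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. 75 (1992).

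\end{thebibliography}

\end{document}
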